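# On the embedding of Riemann surface laminations in complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A solenoid over a Riemann surface $\Sigma$ is the inverse limit of a tower of finite unramified coverings of $\Sigma$. It is a minimal lamination by Riemann surfaces, which embeds holomorphically in $\mathbb C^2$ locally and in $\mathbb C^3$ or $\mathbb P^3$ globally.

We show that the dimension three cannot be lowered. Over every Riemann surface with non-abelian fundamental group there is a solenoid which embeds holomorphically in no complex surface, whatever complex structure is put on its leaves. Two further results come from the same obstruction. First, embeddings into the unit ball of $\mathbb C^2$ of random finite coverings of a bordered surface must degenerate as the degree grows. Secondly, there is a Galois covering of a compact curve which is not quasi-isometric to a leaf of any compact lamination in a complex surface, nor of any $C^1$ foliation of a closed manifold.

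*Mathematics Subject Classification.* 32Q40, 37F75, 57R30, 30C65, 05C80.

## 1. Introduction

This article gives a negative answer to the embedding problem for Riemann surface solenoids in complex dimension two. The obstruction also applies to finite coverings of bordered surfaces and to the large-scale geometry of leaves.

Every open Riemann surface embeds in $\mathbb C^3$. Whether it always embeds in $\mathbb C^2$ is a long-standing question, raised in particular by Bell and Narasimhan [5]; see [12] for the case of bordered surfaces. The embedding problem for laminations was studied by Ghys [13] and Deroin [8], with projective spaces as targets. Fornæss, Sibony and Wold [11] constructed projective embeddings of inverse limits of coverings. For a solenoid over a Riemann surface, general position gives an embedding in $\mathbb C^3$ or $\mathbb P^3$.

Dimension two has been much less clear. The restrictions known to us are of two kinds. Some concern special surfaces, chiefly $\mathbb P^2$, and come from intersection theory (see [10]). Others concern embeddings in a trivial line bundle which commute with the projection to the base [9]. As far as we know, it has remained undecided whether every solenoid embeds in *some* complex surface. A solenoid is locally the product of a disc and a Cantor set, so there is no local obstruction. Over an open surface there is no topological obstruction either.

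We construct, over any Riemann surface with non-abelian fundamental group, a solenoid which embeds in no complex surface. The target need not be Stein, Kähler or compact, and the embedding need not be proper or transversely smooth. This is Theorem 7.3, our main result. Taking the base to be $\mathbb C\setminus\{0,1\}$ shows that the Bell–Narasimhan statement is false for solenoids. Theorem 6.1 is a version for finite coverings: embeddings in $\mathbb C^2$ cannot be chosen with uniform bounds, although in $\mathbb C^3$ they can. The question for a single Riemann surface is not settled here.

Theorem 5.3 concerns the realization of quasi-isometry types by leaves. Manifolds of bounded geometry which are not leaves were found by Attie–Hurder [3] and Zeghib [22], and in codimension one by Schweitzer [20]. On the other hand, every such manifold is a leaf of an abstract compact lamination [1]. Those counterexamples rely on geometry which varies irregularly at infinity. Ours have cocompact isometry groups, and they exclude $C^1$ foliations of all codimensions.

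The method starts from the well-known fact that the holonomy of a lamination in a complex surface is quasiconformal (cf. [4], [13]). We prove that a finite graph whose edges are realized by a few quasisymmetric maps has an economical description, which a random graph does not have. The counting is a single-scale form of the argument showing that random graphs have large twin-width ([6], [15]). The construction of a group containing such graphs follows the plan of Bonnet–Geniet–Tessera–Thomassé [7], which rests on Osajda's work [19].

The sections are arranged as follows. §2 treats the holonomy. The combinatorial estimate is proved in §3 and compared with random graphs in §4. Coverings which are not leaves are constructed in §5, and finite coverings are considered in §6. The embedding dimension of solenoids is determined in §7.

## 2. The holonomy of a lamination in a complex surface

A *lamination* is a locally compact metrizable space $M$ covered by open *boxes* $U\cong B\times T$, where $B$ is an open Euclidean ball. The changes of charts are locally of the form $(\zeta,t)\mapsto(\alpha(\zeta,t),\beta(t))$. The sets $B\times\{t\}$ are the *plaques*, and they join into *leaves*. A path is *leafwise* if it lies locally in a plaque. A set is *saturated* if it is a union of leaves.

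We have a *Riemann surface lamination* if $B\subset\mathbb C$ and $\alpha$ is holomorphic in $\zeta$. A *holomorphic embedding* of it in a complex manifold is a continuous injective map which is a holomorphic immersion on each plaque.

For $K\ge2$, let $Q(K)$ be the class of injective maps $h$ between subsets of $\mathbb R^q$ such that $h$ and $h^{-1}$ both satisfy
$$|x-a|\le t|x-b|\ \Longrightarrow\ |h(x)-h(a)|\le Kt^K|h(x)-h(b)|\qquad(t\ge1).\tag{2.1}$$
Composing with similarities does not change $K$. Bi-Lipschitz maps belong to some $Q(K)$. So does the composition of two such maps, with a constant depending only on those of the factors.

We use the $\lambda$-lemma in the following form ([17], [21]; see [2, Chapters 3 and 12]). Let $\{f_t\}$ be holomorphic functions on a disc $|\lambda|<r$ with pairwise disjoint graphs. Then $f_t(0)\mapsto f_t(\lambda)$ extends to a quasiconformal homeomorphism of $\mathbb C$. It therefore belongs to $Q(K)$, with $K$ depending only on $|\lambda|/r$.

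A family $\mathfrak M$ of saturated subsets of $M$ is *uniformly transversely quasisymmetric* if there are boxes $U_i$ covering $M$, and continuous maps $y_i:U_i\to\mathbb R^q$ constant on plaques, such that:

(a) for each $M'\in\mathfrak M$, the map $y_i$ separates the plaques of $U_i$ lying in $M'$;

(b) each $x\in U_i\cap U_j$ has a neighborhood $W$ and a constant $K$ such that, for each $M'\in\mathfrak M$, we have $y_j=h\circ y_i$ on $W\cap M'$ for some $h\in Q(K)$.

We call $M$ *transversely quasisymmetric* if this holds for $\mathfrak M=\{M\}$. A $C^1$ foliation is an example, since its transverse changes of coordinates are locally bi-Lipschitz.

**Lemma 2.1.** *Let $\iota$ be a continuous map of a Riemann surface lamination $M$ into a complex surface, which is a holomorphic immersion on each plaque. Then the saturated sets on which $\iota$ is injective form a uniformly transversely quasisymmetric family, with $q=2$.*

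*Proof.* Given a point of $M$, choose holomorphic coordinates $(z,w)$ centered at its image, with $dz\ne0$ along its plaque. On the nearby plaques, $z\circ\iota$ is univalent on a fixed disc and covers a fixed disc $|z|<r$. So the point lies in a box $U$ whose plaques are mapped onto graphs
$$w=f_t(z),\qquad |z|<r,$$
depending continuously on $t$. Put $y=f_t(0)$. If $\iota$ is injective on $M'$, the graphs coming from $M'$ are disjoint. This gives (a).

Let $U'$ be a second such box, with data $(z',w')$ and $y'$, and let $x\in U\cap U'$. Consider the two transversals through $\iota(x)$,
$$V=\{z=z(\iota x)\},\qquad V'=\{z'=z'(\iota x)\}.$$
Take a small box $W\subset U\cap U'$ around $x$. By Hurwitz's theorem we may assume that, for every plaque $P$ of $W$, the disc $\iota(P)$ meets $V$ and $V'$ at points $c(P)$ and $c'(P)$. These tend to $\iota(x)$ as $P$ tends to the plaque of $x$.

Let $t_0$ be the parameter of $x$ in $U$, and use the coordinates
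$$u=z-z(\iota x),\qquad v=w-f_{t_0}(z).$$
The plaques of $U$ become graphs $v=g_t(u)$ with $g_{t_0}=0$. Near the origin, $V'$ is a graph $u=\varphi(v)$ with $\varphi(0)=0$.

Choose $\rho,\varepsilon>0$ so that the $g_t$ are defined for $|u|\le\rho$, and $2|\varphi(v)|\le\rho$ for $|v|\le\varepsilon$. For $t$ near $t_0$ we have $|g_t|<\varepsilon$ on $|u|\le\rho$. By Rouché's theorem the equation
$$v=g_t(\lambda\varphi(v)),\qquad|\lambda|<2,$$
has exactly one solution $v_t(\lambda)$ in $|v|<\varepsilon$, and this solution is holomorphic in $\lambda$. After shrinking $W$, we have $v_t(0)=v(c(P))$ and $v_t(1)=v(c'(P))$ whenever $P$ lies in the plaque with parameter $t$.

None of these choices involves $M'$. Now restrict to plaques in $M'$. The functions $v_t$ have disjoint graphs, because a point $(\lambda\varphi(v),v)$ lies on at most one of the corresponding graphs $g_t$. Consider the chain
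$$y(P)\mapsto v(c(P))\mapsto v(c'(P))\mapsto w'(c'(P))\mapsto y'(P).$$
The $\lambda$-lemma applies to the first, second and fourth maps. The third is a change of holomorphic coordinate on $V'$, so it is bi-Lipschitz near the origin. All constants are independent of $M'$, which proves (b). ∎

On a compact set only finitely many of these maps are needed.

**Lemma 2.2.** *Let $\mathfrak M$ be uniformly transversely quasisymmetric, let $E\subset M$ be compact, and let $\mathcal O$ be an open cover of $M$. There exist a map $\tau:E\to[0,1)^q$, a finite open cover $\mathcal W$ of $E$, and numbers $A,K$ with the following properties for every $M'\in\mathfrak M$.*

1. *There is a set $\mathcal H\subset Q(K)$ of at most $A$ maps such that, if $x,x'\in E\cap M'$ are joined by a leafwise path inside a member of $\mathcal W$, then $\tau(x')=h(\tau(x))$ for some $h\in\mathcal H$.*
2. *Two points of $E\cap M'$ with the same image under $\tau$ lie in one plaque of one of finitely many fixed boxes. These boxes are subordinate to $\mathcal O$, and each is relatively compact in a larger box.*

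*Proof.* Properties (a) and (b) pass to smaller product boxes. So we can choose finitely many boxes $U_i$ as in (2), and compact sets $E_i\subset U_i$ covering $E$. After composing the $y_i$ with similarities, their images are disjoint subsets of $[0,1)^q$. Define $\tau(x)=y_i(x)$, where $i$ is the least index with $x\in E_i$. Then (2) follows from (a).

For $z\in E$, choose a neighborhood $W_z$ which misses every $E_i$ not containing $z$ and lies in $U_i$ whenever $z\in E_i$. We also require it to satisfy (b) for all pairs $i,j$ with $z\in E_i\cap E_j$. Let $\mathcal W$ be a finite subcover, and let $\mathcal H$ consist of the corresponding maps from (b).

Suppose that a leafwise path in $W_z$ joins $x\in E_i$ to $x'\in E_j$. Then $z\in E_i\cap E_j$, and $y_i$ is constant along the path. Hence $y_j(x')=h(y_i(x'))=h(y_i(x))$. ∎

## 3. Partitions adapted to quasisymmetric maps

Graphs may have loops and multiple edges. If $\mathcal P$ is a partition of the vertices of a finite graph, let $e(\mathcal P)$ be the number of unordered pairs $\{P,P'\}$ of parts joined by an edge. The case $P=P'$ is included.

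**Lemma 3.1.** *Let $\mathcal G$ be a set of at most $A$ injective maps between subsets of $\mathbb R^q$, closed under taking inverses. Suppose that $H\ge1$ and that every $h\in\mathcal G$ satisfies*
$$|x-a|\le|x-b|\ \Longrightarrow\ |h(x)-h(a)|\le H|h(x)-h(b)|.\tag{3.1}$$
*Let $\Theta$ be a graph with $n$ vertices, and let $p$ map its vertices into $[0,1)^q$, at most $s$-to-one. Suppose that for each edge $uv$ there is $h\in\mathcal G$ with $p(v)=h(p(u))$. Then the vertices have a partition $\mathcal P$ into sets of size at most $2^qs$ with*
$$e(\mathcal P)\le A\,(6H\sqrt q)^q\,(n/s+1).$$

*Proof.* We remove the parts one at a time, using half-open dyadic cubes. While more than $s$ vertices remain, choose a dyadic cube which contains the images of more than $s$ remaining vertices and is minimal with this property. Such a cube exists because $p$ is at most $s$-to-one. Let $P$ be the set of all remaining vertices over this cube, and let $\delta(P)$ be its side. By minimality, $s<|P|\le2^qs$.

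The vertices left at the end, if any, form a last part, with cube $[0,1)^q$. There are at most $n/s+1$ parts, and each is a union of fibers of $p$.

A dyadic cube of side $\delta$ meets $p(P)$ for at most one part with $\delta(P)\ge\delta$. Indeed, it is contained in the cube of the first such part, which takes all the remaining vertices over it. Put $c=2H\sqrt q$. We deduce:

$(*)$ *A set of diameter $d$ meets $p(P)$ for at most $(2c+2)^q$ parts with $c\,\delta(P)\ge d$.*

For $d=0$ this is clear. For $d>0$, take a power $\delta$ of $2$ with $d/2c<\delta\le d/c$. The set meets at most $(d/\delta+2)^q$ dyadic cubes of side $\delta$, and $(*)$ follows.

For $h\in\mathcal G$ put $I(P,h)=h(p(P)\cap\operatorname{dom}h)$. Say that $P$ *sees* $P'$ if, for some $h\in\mathcal G$,
$$I(P,h)\cap p(P')\neq\emptyset\quad\text{and}\quad\operatorname{diam}I(P,h)\le c\,\delta(P').$$
By $(*)$, each part sees at most $A(2c+2)^q\le A(6H\sqrt q)^q$ parts. It remains to show that, of two parts joined by an edge, one sees the other.

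Let $x\in p(P)$ and $x'=h(x)\in p(P')$, and suppose that $P$ does not see $P'$. Then $\operatorname{diam}I(P,h)>2\sqrt q\,\delta(P')$. So there is $b\in p(P)\cap\operatorname{dom}h$ with
$$|x'-h(b)|>\sqrt q\,\delta(P').$$
Every $a'\in p(P')\cap\operatorname{dom}h^{-1}$ satisfies $|x'-a'|\le|x'-h(b)|$. Applying (3.1) to $h^{-1}$ gives
$$|x-h^{-1}(a')|\le H|x-b|\le H\sqrt q\,\delta(P).$$
Thus $I(P',h^{-1})$ contains $x$ and has diameter at most $c\,\delta(P)$. That is, $P'$ sees $P$. ∎

## 4. Incompressible graphs

A graph with $n$ vertices is *incompressible* if $e(\mathcal P)>n/20$ for every partition $\mathcal P$ into sets of size at most $n^{1/10}$. For permutations $\sigma_1,\sigma_2$ of $\{1,\dots,n\}$, let $\Theta(\sigma_1,\sigma_2)$ be the graph with the $2n$ edges $v\to\sigma_i(v)$.

**Lemma 4.1.** *Let $\sigma_1,\sigma_2$ be independent uniformly random permutations. With probability tending to $1$ as $n\to\infty$, the graph $\Theta(\sigma_1,\sigma_2)$ is connected, and it is incompressible after the removal of any set of at most $n/20$ edges.*

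*Proof.* The probability that there is a proper non-empty invariant subset is at most $\sum_{j=1}^{n-1}\binom nj^{-1}$, which tends to $0$.

Removing an edge lowers $e(\mathcal P)$ by at most one. So it suffices to exclude partitions into sets of size at most $n^{1/10}$ with $e(\mathcal P)\le n/10$. There are at most $n^n$ partitions. For each, there are at most $(n^2+1)^{n/10}\le2^nn^{n/5}$ choices of a set of at most $n/10$ pairs of parts.

Fix these data. Let $d_v$ be the number of vertices whose part is paired with the part of $v$. Then $\sum_vd_v\le n\cdot n^{1/5}$. By the inequality of the means, at most $\prod_vd_v\le n^{n/5}$ permutations use only the allowed pairs. Since $n!\ge(n/e)^n$, the total probability is at most
$$n^n\,2^nn^{n/5}\left(\frac{n^{n/5}}{n!}\right)^2\le\left(2e^2n^{-2/5}\right)^n\longrightarrow0.\qquad∎$$

The next statement is the obstruction used in the rest of the article.

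**Proposition 4.2.** *Given $q,K,A,N$, there is a constant $C\ge1$ with the following property. Let $\mathcal H\subset Q(K)$ have at most $A$ elements, and let $\ell\ge1$. Let $\Theta$ be an incompressible graph with $n$ vertices, and let $p$ map its vertices into $[0,1)^q$, at most $N$-to-one. Suppose that for each edge $uv$, some composition of at most $\ell$ maps from $\mathcal H\cup\mathcal H^{-1}$ takes $p(u)$ to $p(v)$. Then*
$$\log n\le C^\ell.$$

*Proof.* There are at most $(2A+1)^\ell$ such compositions, and they form a set closed under inverses. By (2.1) they satisfy (3.1) with $H=K^{K^\ell}$, because $1+K+\dots+K^{\ell-1}\le K^\ell$.

Put $s=\lfloor2^{-q}n^{1/10}\rfloor$. If $s\ge N$, then Lemma 3.1 and incompressibility give
$$\frac n{20}<(2A+1)^\ell(6H\sqrt q)^q\,\frac{2n}s.$$
In every case, therefore,
$$s\le\max\{N,\ 40(2A+1)^\ell(6H\sqrt q)^q\}.$$
Taking logarithms proves the claim. ∎

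## 5. Coverings which are not leaves

Let the oriented edges of a finite graph $\Theta$ be labelled by a set $S$. The labelling is *reduced* if two edges with the same label never have the same origin or the same terminus. A *piece* is a reduced path whose label can also be read along a different path.

The condition $C'(1/6)$ requires a reduced labelling in which every piece contained in a simple closed path $\gamma$ has length less than $|\gamma|/6$. We use Gromov's graphical small cancellation theorem ([18], [14, Lemma 4.1]): under this condition, each component of $\Theta$ maps injectively, preserving labels, into the Cayley graph of
$$G(\Theta)=\langle S\mid\text{labels of simple closed paths of }\Theta\rangle.$$

**Lemma 5.1.** *There is a finite set $S$ such that, for all large $n$, some incompressible graph with $n$ vertices has a $C'(1/6)$ labelling by $S$.*

*Proof.* Put $t=\lfloor\frac1{12}\log_3n\rfloor$ and $g=6t$, and choose $\sigma_1,\sigma_2$ at random.

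Follow a non-empty reduced word of length at most $g$ from a given vertex, revealing the permutations as needed. Until the path revisits a vertex, each step uses a new value, and it hits an earlier vertex with probability at most $g/(n-g)$. So the word fixes the vertex with probability at most $g^2/(n-g)$.

There are at most $2\cdot3^g\le2\sqrt n$ such words. The expected number of vertices on cycles of length at most $g$ is therefore $O(\sqrt n\log^2n)$. Delete all edges at these vertices. By Markov's inequality and Lemma 4.1, we obtain for large $n$ an incompressible graph $\Theta$ of girth greater than $6t$.

Let $k=(4\cdot3^{48})^2$ and $S=\{1,2\}\times\{1,\dots,k\}$. Label an edge $\epsilon$ belonging to $\sigma_i$ by $(i,\alpha(\epsilon))$, where the $\alpha(\epsilon)$ are independent and uniform. This labelling is reduced.

Consider two distinct reduced paths of length $t$ which spell the same word in $\sigma_1,\sigma_2$. There are at most $n^24^t$ such pairs. The two paths start at different vertices, so their $j$-th edges differ for every $j$. Both are simple, so each edge occurs in at most two of the $t$ equations expressing that their labels agree. These equations form paths and cycles, and at least $t/2$ of them are independent. Hence the labels agree with probability at most $k^{-t/2}$.

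Since $n<3^{24t}$, we have $n^24^tk^{-t/2}<1$. For some labelling, then, every piece has length less than $t$. ∎

**Lemma 5.2.** *There exist a finitely presented group $\Gamma$, a constant $C_0$, and incompressible graphs $\Theta_m$ $(m\ge1)$ with $n_m\ge3^{m^m}$ vertices, such that the vertices of $\Theta_m$ inject into $\Gamma$ with adjacent vertices at word distance at most $C_0m$.*

*Proof.* The conditions in Lemma 5.1 are decidable. In a fixed effective enumeration, let $\Theta_m$ be the first labelled graph which satisfies them and has at least $3^{m^m}$ vertices. The free product $G$ of the groups $G(\Theta_m)$ is recursively presented. List its generators $g_1,g_2,\dots$ factor by factor, so that those of $G(\Theta_m)$ have index at most $m|S|$.

In $G*\langle x,y\rangle$ put $x_j=y^{-j}xy^j$. The $x_j$ freely generate a free group. So do the $g_jx_j$, since they project to the $x_j$. Form the HNN extension with stable letter $u$ and relations $u^{-1}x_ju=g_jx_j$. It contains $G$, is generated by $x,y,u$, and is recursively presented. In it $g_j$ has length at most $4j+4$.

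By Higman's theorem [16], every finitely generated recursively presented group embeds in a finitely presented group. Let $\Gamma$ be such a group for our extension. Each component of $\Theta_m$ injects into $\Gamma$ with the required bound. Since $\Gamma$ is infinite, left translations make the images of the components disjoint. ∎

In the next theorem the charts are $C^1$ along plaques with continuous leafwise derivatives, and the leaves carry a Riemannian metric which is continuous on $M$.

**Theorem 5.3.** *The group $\Gamma$ has no quasi-isometric embedding into a leaf of a compact transversely quasisymmetric lamination $M$. Consequently, there exist a Galois covering of a compact Riemann surface, and the universal covering of a closed $4$-manifold, neither of which is quasi-isometric to a leaf of*

1. *a compact Riemann surface lamination holomorphically embedded in a complex surface, or*
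2. *a $C^1$ foliation, of any codimension, of a closed manifold.*

*Proof.* Let $f$ be such an embedding, and apply Lemma 2.2 with $E=M$. By compactness there is $\delta>0$ such that every leafwise path of length at most $\delta$ lies in a member of $\mathcal W$.

The plaques in Lemma 2.2(2) have uniformly bounded diameter in their leaves. Hence $p=\tau\circ f$ is at most $N$-to-one for some $N$.

The images of adjacent vertices of $\Theta_m$ are joined by a leafwise path of length $O(m)$. So their values under $p$ are related by at most $C_1m$ maps from $\mathcal H$, where $C_1$ is independent of $m$. Proposition 4.2 gives
$$m^m\le\log n_m\le C^{C_1m},$$
which is false for large $m$.

Finally, $\Gamma$ is a quotient of a closed surface group, and it is the fundamental group of a closed smooth $4$-manifold. The corresponding coverings are quasi-isometric to $\Gamma$. The laminations in (1) are transversely quasisymmetric by Lemma 2.1, and those in (2) by the observation preceding that lemma. ∎

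## 6. Finite coverings in the unit ball

Let $\Sigma$ be a Riemann surface with a conformal metric, and let $a,b$ be loops at a base point. The monodromies along $a$ and $b$ of an unramified covering of degree $n$ define a graph $\Theta(\sigma_1,\sigma_2)$ on the fiber. We give the covering the pulled-back metric.

**Theorem 6.1.** *For every $\eta>0$ there is $n_0$ with the following property. Let $\Sigma'\to\Sigma$ be an unramified covering of degree $n\ge n_0$ whose monodromy graph is incompressible. Then every injective holomorphic map $F$ of $\Sigma'$ into the unit ball of $\mathbb C^2$ satisfies $|dF|<\eta$ at some point over $a\cup b$.*

*Proof.* Let $T$ be the space of holomorphic maps from the universal covering $\tilde\Sigma$ to the closed unit ball. It is compact by Montel's theorem. Let deck transformations act on $\tilde\Sigma\times T$ by $\gamma(\zeta,\phi)=(\gamma\zeta,\phi\circ\gamma^{-1})$. The quotient is a Riemann surface lamination fibered over $\Sigma$, with the tautological map $\iota[\zeta,\phi]=\phi(\zeta)$.

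Let $M$ be the open subset where the leafwise derivative of $\iota$ is non-zero. Let $E\subset M$ be the compact set of points over $a\cup b$ where $|d\iota|\ge\eta$. Apply Lemmas 2.1 and 2.2, taking for $\mathcal O$ the preimages of discs in $\Sigma$.

The leafwise lifts of $a$ and $b$ which lie in $E$ form a compact family. So there is an integer $r$ such that each of them splits into $r$ arcs, each contained in a member of $\mathcal W$. The numbers $A,K,r$ do not depend on the covering.

Suppose that $|dF|\ge\eta$ over $a\cup b$. For $x\in\Sigma'$, choose a lift $\kappa:\tilde\Sigma\to\Sigma'$ of the projection and a point $\zeta$ with $\kappa(\zeta)=x$. Put $j(x)=[\zeta,F\circ\kappa]$, which is independent of the choices. The map $j$ takes components of $\Sigma'$ onto leaves, and $\iota\circ j=F$. Thus $M'=j(\Sigma')\cap M$ is saturated in $M$, and $\iota$ is injective on it.

A plaque lying over a disc meets the fiber over the base point at most once. Hence $p=\tau\circ j$ is injective on the fiber of $\Sigma'$. Each edge of the monodromy graph is realized by $r$ maps from $\mathcal H$. Proposition 4.2 gives $\log n\le C^r$. ∎

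Suppose that $\Sigma$ is the interior of a compact bordered surface other than a disc or an annulus, and that $a,b$ belong to a free basis of its fundamental group. By Lemma 4.1, the theorem applies to a random covering of degree $n$ with probability tending to $1$.

There is no such degeneration in $\mathbb C^3$. Every finite covering extends over a slightly larger open surface, and injective immersions are dense among the holomorphic maps of an open Riemann surface into $\mathbb C^3$ [23, §5.3]. Approximating the pull-back of one fixed immersion gives embeddings into the unit ball with a lower bound for $|dF|$ independent of the covering.

## 7. The embedding dimension of solenoids

A *solenoid* over $\Sigma$ is the inverse limit $\mathcal S$ of a tower
$$\Sigma=\Sigma_0\leftarrow\Sigma_1\leftarrow\Sigma_2\leftarrow\cdots$$
of connected finite unramified coverings, each of degree greater than one. The projection $\pi:\mathcal S\to\Sigma$ is a bundle whose fiber $\mathcal C$ is a Cantor set. The preimages of discs are boxes for a Riemann surface lamination in which every leaf is dense.

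The upper bound is the usual general position argument (cf. [11]).

**Lemma 7.1.** *Every solenoid over $\Sigma$ embeds holomorphically in $\mathbb C^3$ if $\Sigma$ is open, and in $\mathbb P^3$ if $\Sigma$ is compact.*

*Proof.* We choose injective holomorphic immersions $F_m$ of $\Sigma_m$, with $F_{m+1}$ as close as we wish to the pull-back of $F_m$ on compact sets.

For open $\Sigma$, use the density statement quoted in §6. For compact $\Sigma$ of genus $g\ge1$, fix a line bundle of degree $2g+1$. Its pull-back to $\Sigma_m$ has degree at least $2g(\Sigma_m)+1$, so it is very ample. A generic quadruple of sections then embeds $\Sigma_m$ in $\mathbb P^3$, and we perturb the pull-back of the preceding quadruple.

Exhaust $\Sigma$ by compact sets $E_m$, and pull back a conformal metric to each $\Sigma_m$. Over $E_m$ there are positive lower bounds for $|dF_m|$, and for the distance between $F_m(x)$ and $F_m(x')$ when $d(x,x')\ge1/m$. Choose all later perturbations so small that the sequence converges and half of these bounds survives in the limit.

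The limit is continuous and is a holomorphic immersion on plaques. For two distinct points of $\mathcal S$, the distance between their projections to $\Sigma_m$ is non-decreasing in $m$ and eventually positive. So the limit is injective. ∎

Suppose now that $\pi_1(\Sigma)$ is non-abelian. It is then either free of rank at least two or a surface group of genus at least two. So it maps onto a free group of rank two. Let $a,b$ be loops which map to the free generators.

**Lemma 7.2.** *There exist a solenoid over $\Sigma$, integers $\ell_m$, and incompressible graphs $\Theta_m$ with $n_m$ vertices, such that $\log n_m>m^{\ell_m}$ and the following holds. The vertices of $\Theta_m$ inject into $\mathcal C$, and adjacent vertices are related by the monodromy of a word of length at most $\ell_m$ in $a^{\pm1},b^{\pm1}$.*

*Proof.* Let $X_0$ be the graph with one vertex and two loops labelled $a,b$. We construct a tower of finite connected covering graphs $X_m$. Each will have two distinguished edges $\epsilon_1,\epsilon_2$ whose removal leaves a connected graph $Y_m$. For $m=0$ these are the two loops.

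Given $X_m$, let $\ell_m$ be twice its number of vertices. Choose $n_m\ge40$ with $\log n_m>m^{\ell_m}$, and permutations $\sigma_1,\sigma_2$ satisfying the conclusions of Lemma 4.1. To form $X_{m+1}$, take $n_m$ copies of $Y_m$, and lift $\epsilon_i$ so that it runs from copy $v$ to copy $\sigma_i(v)$.

Choose two edges of $\Theta(\sigma_1,\sigma_2)$ outside a spanning tree. Let $\Theta_m$ be the graph left after their removal; it is connected and incompressible. Distinguish the two corresponding edges of $X_{m+1}$. Then $Y_{m+1}$ consists of the copies of $Y_m$, joined according to $\Theta_m$.

Fix a vertex of $Y_m$, and represent the vertex $v$ of $\Theta_m$ by its copy in the $v$-th copy of $Y_m$. Adjacent representatives are joined in $Y_{m+1}$ by paths of length at most $\ell_m$.

Through the epimorphism onto the free group, the $X_m$ define a tower of connected coverings of $\Sigma$. Its fiber $\mathcal C$ is the inverse limit of their vertex sets. The first copy of $Y_m$ gives a label-preserving section $Y_m\to Y_{m+1}$. By iterating these sections, the vertices of each $Y_m$ inject into $\mathcal C$, and edges labelled $a$ or $b$ become instances of the corresponding monodromy. ∎

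**Theorem 7.3.** *Let $\Sigma$ be a Riemann surface with non-abelian fundamental group. There is a solenoid $\mathcal S$ over $\Sigma$ such that no Riemann surface lamination homeomorphic to $\mathcal S$ embeds holomorphically in a complex surface. In particular, the least dimension of a complex manifold in which $\mathcal S$ embeds holomorphically is three.*

*Proof.* Take $\mathcal S$ from Lemma 7.2. Suppose that a Riemann surface lamination $M$ homeomorphic to $\mathcal S$ has such an embedding, and identify the two spaces. By Lemma 2.1, $M$ is transversely quasisymmetric.

Every path in $M$ is leafwise. Otherwise some box $B\times T$ of $M$, contained in $\pi^{-1}(D)\cong D\times\mathcal C$ for a disc $D$, would have an arc in $T$. The product of $B$ with this arc is connected, so it would lie in one disc $D\times\{c\}$. This contradicts invariance of domain.

Apply Lemma 2.2 to $E=\pi^{-1}(a\cup b)$, with $\mathcal O$ the preimages of discs. A plaque of a box subordinate to $\mathcal O$ is connected, so it meets $\mathcal C$ at most once. Hence $\tau$ is injective on $\mathcal C$.

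The lifts of $a$ and $b$ form a compact family of paths in $E$. So there is an integer $r$ such that each lift splits into $r$ arcs, each contained in a member of $\mathcal W$. By Lemmas 2.2 and 7.2, every edge of $\Theta_m$ is then realized by at most $r\ell_m$ maps from $\mathcal H\cup\mathcal H^{-1}$. Proposition 4.2, with $N=1$, gives
$$m^{\ell_m}<\log n_m\le(C^r)^{\ell_m}$$
for every $m$. This is impossible for $m\ge C^r$. The last assertion follows from Lemma 7.1. ∎

**Remarks.**

1. Some hypothesis on $\Sigma$ is necessary. Every solenoid over an annulus $0<\rho<|z|<1$ embeds holomorphically in $\mathbb C^2$ by $\big(z,\sum_m\varepsilon_mz^{1/d_m}\big)$. Here $d_m$ is the degree of $\Sigma_m$ over $\Sigma$, and the $\varepsilon_m$ decrease fast enough.

2. Over an open surface the obstruction is not topological. The group $\pi_1(\Sigma_m)$ is free, so the monodromy of $\Sigma_{m+1}\to\Sigma_m$ lifts to a braid group. This gives a continuous function $f_m:\Sigma_{m+1}\to\mathbb C$ separating the points of each fiber. For positive continuous functions $\varepsilon_m$ on $\Sigma$ which decrease fast enough, $\big(\pi,\sum_m\varepsilon_mf_m\big)$ embeds $\mathcal S$ topologically in $\Sigma\times\mathbb C$.
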